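\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ri}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{Nearly Optimal Topological Dimension Reduction\\Using Mutual Information}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Rips filtration of an $n$-point metric space can have homology in degree
$\Omega(n)$. We ask how high the degree of a \emph{long} bar can be. For every
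fixed $c\geq 2$, we prove that the largest degree of a class that survives
from a scale $\alpha$ to the scale $c\alpha$ is $(\log n)^{1+\Theta(1/c)}$. For
$c\geq\log\log n$ it is $O(\log n)$. Hence the Rips filtration of every finite
metric space has an $O(\sqrt{\log\log n})$-approximation of dimension
$O(\log n)$, and this quality is optimal up to a factor
$O(\sqrt{\log\log\log n})$. Approximations of this dimension that are built on
metric embeddings lose a power of $\log n$. For fixed $c\geq 3$, the doubling
dimension can replace $\log n$.

We also obtain a discrete systolic inequality: a homologically essential
$p$-dimensional complex with edge systole $s$ has at least
$\exp(\Omega(p^{1-O(1/s)}))$ vertices, and an exponent of this form is best
possible. The upper bounds come from Morse theory on a space of probabilistic
couplings, combined with a fixed point argument.
\end{abstract}

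\section{Introduction}
\label{section:intro}

\subparagraph*{Motivation and previous work}
The Rips complex $\ri_\alpha$ of a finite metric space consists of all subsets
of diameter at most $\alpha$. Its persistence barcode records when homology
classes appear and disappear as $\alpha$ grows, and the long bars are read as
features of the data. Since the complex has up to $2^n-1$ simplices, one looks
for a smaller \emph{$c$-approximation}, whose barcode is correct up to a factor
$c$ in the scale.

Sheehy~\cite{sheehy} constructed $(1+\eps)$-approximations whose $k$-skeleton
has $n(1/\eps)^{O(\Delta k)}$ simplices, where $\Delta$ is the doubling
dimension. Such a bound leaves open how large $k$ must be if no long bar is to
be missed. Choudhary, Kerber and Raghvendra~\cite{ckr} (see also~\cite{ckr2})
approximated the barcode of an arbitrary metric space in all degrees at once.
They embed the space into $\R^{O(\log n)}$, using Bourgain's
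theorem~\cite{bourgain} and a random projection, and then digitize it with
permutahedra. The resulting complexes have dimension $O(\log n)$ and polynomial
size, and the quality is $\mathrm{polylog}(n)$. They ask how far the quality can
be improved, and they suggest looking for schemes that preserve the topology
without also preserving the geometry. Indeed, the geometry cannot be preserved
much better. Bourgain's distortion $O(\log n)$ is optimal~\cite{llr}, and an
embedding of constant distortion $c$ into a normed space may need
$n^{\Omega(1/c)}$ dimensions~\cite{matousek}. On the topological side,
McCabe~\cite{mccabe} showed that factors below $\sqrt2$ require exponential size
and that every constant factor requires superlinear size.

The question of how high the degree of a robust class can be also arises for
triangulations with few vertices. Adiprasito, Avvakumov and Karasev~\cite{aak}
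triangulated $\RP^p$ with $\exp(O(\sqrt p\log p))$ vertices. Frick, Hosseini,
Myzelev, Narnapatti and Vasileuski~\cite{frick} recently proved that the minimum
is $\exp(\Theta(\sqrt p))$. They show more generally that a map from an
$n$-vertex complex to an aspherical space factors, up to homotopy, through a
complex of dimension $O(\log^2 n)$. Their work is the closest predecessor of
ours. Avvakumov, Balitskiy, Hubard and Karasev~\cite{abhk} studied what is gained
if all non-contractible edge loops have length at least $s$. They proved that a
$p$-essential complex then has at least $\binom{p+\lfloor s/2\rfloor}{p}$
vertices, which is polynomial in $p$ for fixed $s$.

\subparagraph*{Our contributions}
Let $\deg(n,c)$ be the largest $p$ such that
$H_p(\ri_\alpha)\to H_p(\ri_{c\alpha})$ is non-zero for some metric space with at
most $n$ points, some $\alpha>0$ and some coefficients. For $c<2$, the boundary
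of a cross-polytope shows that $\deg(n,c)=\Omega(n)$. For all integers $c\geq2$,
we prove that
\begin{equation}
\label{eq:main}
\Omega\!\left(\frac{(\log n)^{1+1/(3c)}}{c\log c}\right)
\;\leq\;\deg(n,c)+1\;\leq\;
O\!\left((\log n)^{1+1/\lfloor c/2\rfloor}\right),
\end{equation}
with absolute constants on both sides.

\textbf{Upper bound}:
For every integer $r\geq1$, the map $H_p(\ri_\alpha)\to H_p(\ri_{2r\alpha})$
vanishes in all degrees above $O((\log n)^{1+1/r})$
(Theorem~\ref{thm:vanishing}). The case $r=1$ can also be reached by the method
of~\cite{frick}. What is new is that the exponent drops from $2$ towards $1$, so
that the bound is $O(\log n)$ already for $r\approx\log\log n$. Consequently,
every Rips filtration contains an $O(\sqrt{\log\log n})$-approximation of
dimension $O(\log n)$ and size $n^{O(\log n)}$ (Theorem~\ref{thm:approx}). For
doubling dimension $\Delta$ and fixed $r$, we get a $\sqrt{3r}$-approximation of
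size $n2^{O(\Delta^{2+1/r})}$ that is valid in all degrees.

The same theorem shows that a homologically essential $p$-dimensional complex
with edge systole greater than $6r$ has $\exp(\Omega(p^{r/(r+1)}))$ vertices
(Corollary~\ref{cor:systole}). This exceeds the bound of~\cite{frick} for every
$r\geq 2$. It is exponential in $p$ once the systole is of order $\log p$, where
the bound of~\cite{abhk} needs a systole of order $p$.

\textbf{Lower bound}:
We construct spaces that attain the left side of~\eqref{eq:main} over $\F_2$
(Theorem~\ref{thm:lower}). So for fixed $c\geq\sqrt2$, the dimension needed for
a $c$-approximation is $(\log n)^{1+\Theta(1/c^2)}$, and dimension $O(\log n)$
is possible only with a factor $\Omega(\sqrt{\log\log n/\log\log\log n})$.

These results determine the trade-off between quality and \emph{dimension}, up
to the stated precision. They do not settle the trade-off between quality and
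\emph{size}: for general metrics, our complexes have quasi-polynomial size, not
polynomial size.

\textbf{Methods}:
We view a point of $\ri_1$ as a probability distribution $\mu$, and lift it to
the independent coupling $\mu\otimes\mu$ in the simplex of all distributions on
pairs of nearby points. Send the two points of a random pair through noisy
channels that retain $h$ and $h'$ units of information. We call the coupling
acceptable if the two outputs are weakly correlated and share at most $hh'/k$
units. The first main step is that the acceptable couplings have no homology
above degree $O(k)$. The second is a fixed point argument that lets each
coupling choose the channels that are best for its own marginal. Let $J_a$ be
the least mutual information of two copies of that marginal at distance at most
$a-1$. We obtain, roughly,
\[J_{a+b}\lesssim J_aJ_b/k,\qquad J_1\leq\log n .\]
For $k\gg(\log n)^{1+1/r}$, this forces $J_{r+1}$ to be small, which means that
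most of the mass lies in one ball of radius $r$.

Several ingredients come from elsewhere. Bounding a Morse index by playing a
trace estimate against the concavity of entropy is the idea of~\cite{frick}. The
form of our acceptance condition was suggested by stochastic
localization~\cite{eldan,chen-eldan}, although no stochastic calculus is used
below. The fixed point step adapts the argument of Eilenberg and
Montgomery~\cite{em}. The lower bound extends the two-level construction
of~\cite{aak} to many levels.

\subparagraph*{Outline of the paper}
Section~\ref{section:background} fixes notation and proves two topological
lemmas. Section~\ref{section:couplings} studies the space of couplings.
Section~\ref{section:scheme} contains the vanishing theorem and its
consequences, and Section~\ref{section:lower} the lower bound. Open problems are
listed in Section~\ref{section:conclusion}. Three routine verifications are
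given in the appendix.

\section{Topological background}
\label{section:background}

Logarithms are natural unless a base is shown. Homology has coefficients in an
arbitrary abelian group, and in a field when we speak of approximations.

\subparagraph*{Rips complexes and approximations}
Let $(X,d)$ be a finite metric space, with closed balls $B(x,t)$. The simplices
of $\ri_\alpha=\ri_\alpha(X)$ are the non-empty subsets of diameter at most
$\alpha$. (In~\cite{ckr} the bound is $2\alpha$; this does not affect ratios of
scales.) We identify $\ri_\alpha$ with the space of probability distributions on
$X$ whose support is a simplex. The \emph{doubling dimension} of $X$ is at most
$\Delta$ if every ball is covered by at most $2^\Delta$ balls of half the
radius.

As in~\cite{ckr}, a \emph{filtration} is a sequence of simplicial complexes
$(\mathcal K_\alpha)_{\alpha>0}$ connected by simplicial maps. It is
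\emph{nested} if the maps are inclusions, and its \emph{dimension} is the largest
dimension of a simplex in it. It is a \emph{$c$-approximation} of the Rips
filtration if, in every degree $p$, there are linear maps
$H_p(\ri_\alpha)\to H_p(\mathcal K_{c\alpha})$ and
$H_p(\mathcal K_\alpha)\to H_p(\ri_{c\alpha})$ that commute with the structure
maps and whose composites are structure maps. If all maps
$H_p(\ri_\alpha)\to H_p(\ri_{c^2\alpha})$ vanish, then the zero module satisfies
this condition in degree $p$.

\subparagraph*{Barrier functions}
We use Morse theory in the following standard form.

\begin{lemma}
\label{lem:morse}
Let $A\subset\R^N$ be bounded and open, and let $\Phi:A\to\R$ be smooth and tend
to $+\infty$ at $\partial A$. Suppose that at each point, the Hessian of $\Phi$
is positive semidefinite on some subspace of codimension at most $k$. Then
$H_i(A)=0$ for all $i>k$.
\end{lemma}
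\begin{proof}
By Sard's theorem, adding a generic linear function turns $\Phi$ into a Morse
function. The Hessian does not change, so all critical points have index at most
$k$. The sublevel sets are compact. By~\cite[Thm.~3.5]{milnor}, $A$ has the
homotopy type of a CW complex of dimension at most $k$.
\end{proof}

\subparagraph*{Families of open sets}
The next lemma concerns a family of sets $A_b$ that is indexed by the points of
the ambient space. It gives information on the set of points that belong to their
own member of the family.

\begin{lemma}
\label{lem:gluing}
Let $\Omega\subset\R^N$ be bounded, open and convex. Let $A_b\subseteq\Omega$,
for $b\in\overline\Omega$, be sets such that $\{(b,x)\mid x\in A_b\}$ is open in
$\overline\Omega\times\Omega$. Put
\[V=\bigcap_{b\in\overline\Omega}A_b\quad\subseteq\quad
U=\{b\in\Omega\mid b\in A_b\}.\]
Let $p\geq1$. If $H_i(A_b)=0$ for all $b$ and all $i\geq p$, then
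$H_p(V)\to H_p(U)$ is zero.
\end{lemma}
\begin{proof}
The set $U$ is open, and so is $V$ because $\overline\Omega$ is compact. We may
assume that $V\neq\emptyset$ and $q:=N-1-p\geq0$, since otherwise $H_p(V)=0$.
Write $\Sph^N=\R^N\cup\{\infty\}$, and let $\check H$ denote reduced \v{C}ech
cohomology. Alexander duality~\cite[Sec.~6.2]{spanier} gives isomorphisms
$\tilde H_i(W)\cong\check H^{N-1-i}(\Sph^N\setminus W)$ for non-empty open
$W\subseteq\R^N$, natural with respect to inclusions. So it suffices to show
that the inclusion of $B=\Sph^N\setminus U$ into $Z=\Sph^N\setminus V$ induces
zero on $\check H^q$.

Since $\overline\Omega$ is compact and convex, Tietze's theorem provides a
retraction $\rho:\Sph^N\to\overline\Omega$. Extend the family by
$A_b=A_{\rho(b)}$, and consider the compact set
\[C=\{(b,x)\in B\times\Sph^N\mid x\notin A_b\}\]
with its projections $f:C\to B$ and $g:C\to Z$. The fiber of $f$ over $b$ is
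$\Sph^N\setminus A_b$. By duality, its cohomology $\check H^j$ vanishes for
$j\leq q$. The Vietoris--Begle theorem~\cite[Thm.~6.9.15]{spanier} states that a
continuous surjection of compact Hausdorff spaces with such fibers induces an
isomorphism on $\check H^q$.

The map $f$ has two sections, $s_1(b)=(b,b)$ and $s_2(b)=(b,\infty)$. On
$\check H^q$, both induce the inverse of $f^\ast$, so
$(gs_1)^\ast=(gs_2)^\ast$. But $gs_1$ is the inclusion $B\subseteq Z$, and $gs_2$
is constant.
\end{proof}

\section{Couplings and mutual information}
\label{section:couplings}

In this section the scale is $1$. Distributions on $X$ are column vectors, and
distributions on $X\times X$ are matrices. We write
$\Ent(\nu)=-\sum_z\nu_z\log\nu_z$ for the entropy. The \emph{mutual information}
of a distribution $\gamma$ on $X\times X$ with marginals $\nu,\nu'$ is
\[\Inf(\gamma)=\Ent(\nu)+\Ent(\nu')-\Ent(\gamma)
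=\sum_{z,z'}\gamma_{zz'}\log\frac{\gamma_{zz'}}{\nu_z\nu'_{z'}} .\]
If $\gamma$ is supported on a set $P$, then Jensen's inequality gives
\begin{equation}
\label{eq:jensen}
\Inf(\gamma)\geq-\log\,(\nu\otimes\nu')(P)\geq0 .
\end{equation}

Let $E=\{(x,y)\mid d(x,y)\leq1\}$, and let $\Pi$ be the simplex of symmetric
distributions supported on $E$. We call its elements \emph{couplings}, and write
$\mu_\pi$ for the marginal of $\pi\in\Pi$. Interiors and Hessians are taken in
the affine hull of $\Pi$. An interior coupling is positive on all of $E$, so its
marginal is positive on all of $X$. If $\mu\in\ri_1$, then $\mu\mu^T\in\Pi$.

\subparagraph*{Tests}
We fix a small $\kappa>0$, whose value is chosen in
Section~\ref{section:scheme}. We then fix $\eps>0$ so small that
$\eps|X|(\diam X)^2\leq1$ and that
\[\Ent_\eps(\nu):=-\sum_{z\in X}(\nu_z+\eps)\log(\nu_z+\eps)\]
differs from $\Ent(\nu)$ by at most $\kappa$ for every distribution $\nu$ on $X$.
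These two parameters only serve to make certain inequalities strict.

A \emph{channel} is a non-negative $X\times X$ matrix $Q$ whose rows $Q_x$ sum to
$1$. A \emph{test} is a triple $(Q,Q',k)$ of two channels and a real number
$k>0$. Given a test and a coupling $\pi$ with marginal $\mu$, we put
\[\nu=Q^T\mu,\qquad D=\diag(\nu_z+\eps),\qquad
h=\Ent_\eps(\nu)-\sum_x\mu_x\Ent(Q_x)+2\kappa,\]
and we define $\nu',D',h'$ from $Q'$ in the same way. The joint distribution of
the input and the output of $Q$ is $\diag(\mu)Q$. Its mutual information is
$\Ent(\nu)-\sum_x\mu_x\Ent(Q_x)$, so
\begin{equation}
\label{eq:h}
\kappa\leq h\leq\Inf(\diag(\mu)Q)+3\kappa .
\end{equation}
The joint distribution of the two outputs is $\gamma=Q^T\pi Q'$. It has marginals
$\nu$ and $\nu'$. With $M=\gamma-\nu\nu'^T$, we define
\[S=\begin{pmatrix}\frac hk D&-M\\[2pt]-M^T&\frac{h'}kD'\end{pmatrix},\qquad
F=\frac{hh'}k+3\kappa-\Ent_\eps(\nu)-\Ent_\eps(\nu')+\Ent(\gamma).\]
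The coupling \emph{passes} the test if $S$ is positive definite and $F>0$. The
first condition bounds the correlation of the two outputs, and the second bounds
their mutual information. Both $S$ and $F$ are continuous in $(\pi,Q,Q')$, also
on the boundary of $\Pi$. So passing is an open condition.

\begin{lemma}
\label{lem:passing}
For $\mu\in\ri_1$, the coupling $\mu\mu^T$ passes every test. If a coupling
passes a test, then $\Inf(\gamma)<hh'/k+5\kappa$.
\end{lemma}
\begin{proof}
The number $F$ differs from $hh'/k+3\kappa-\Inf(\gamma)$ by at most $2\kappa$.
This gives the second claim. For $\pi=\mu\mu^T$ we have $\gamma=\nu\nu'^T$, so
$M=0$ and $\Inf(\gamma)=0$. As $h,h'>0$, the first claim follows.
\end{proof}

\subparagraph*{Curvature}
The set of couplings that pass a test is convex in all but $O(k)$ directions, in
the following sense.

\begin{lemma}
\label{lem:hessian}
Let $\pi$ be an interior coupling that passes the test $(Q,Q',k)$. Then
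$-\log\det S-\log F$ is smooth near $\pi$, and its Hessian at $\pi$ is positive
semidefinite on a subspace of codimension at most $4k+3$.
\end{lemma}
\begin{proof}
Each entry of $\gamma$ is a linear form in $\pi$ with non-negative coefficients.
On the interior of $\Pi$ it is therefore positive or identically zero, and
smoothness follows. Dots denote derivatives along a line $\pi+t\dot\pi$ at $t=0$.
Note that $\nu,\nu',\gamma$ are linear in $\pi$. Put
\[f=D^{-1}\dot\nu,\qquad s=\dot\nu^TD^{-1}\dot\nu=f^TDf,\]
and define $f',s'$ likewise. Then $\ddot h=-s$ and $\ddot h'=-s'$. We first impose
three linear conditions on $\dot\pi$:
\begin{equation}
\label{eq:three}
\dot h=0,\qquad\dot h'=0,\qquad\nu^Tf=0 .
\end{equation}

\emph{The term $-\log\det S$.} Its second derivative is
$\tr(S^{-1}\dot SS^{-1}\dot S)-\tr(S^{-1}\ddot S)$, and the first trace is
non-negative. By~\eqref{eq:three},
\[\ddot S=\begin{pmatrix}-\frac skD&2\dot\nu\dot\nu'^T\\[2pt]
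2\dot\nu'\dot\nu^T&-\frac{s'}kD'\end{pmatrix}
\preceq\begin{pmatrix}2\dot\nu\dot\nu^T-\frac skD&0\\[2pt]
0&2\dot\nu'\dot\nu'^T-\frac{s'}kD'\end{pmatrix},\]
because the difference is $2vv^T$ with $v=(\dot\nu,-\dot\nu')$. Let
$\Sigma,\Sigma'$ be the diagonal blocks of the positive definite matrix $S^{-1}$.
Put $W=D^{1/2}\Sigma D^{1/2}$ and $w=D^{-1/2}\dot\nu$, and define $W',w'$
likewise. Since $s=\|w\|^2$ and $s'=\|w'\|^2$,
\[-\tr(S^{-1}\ddot S)\geq\Big(\frac{\tr W}k\|w\|^2-2w^TWw\Big)
+\Big(\frac{\tr W'}k\|w'\|^2-2w'^TW'w'\Big).\]
The matrix $W$ is positive definite and does not depend on $\dot\pi$. At most
$2k$ of its eigenvalues exceed $\tr W/(2k)$. If $w$ is orthogonal to the
corresponding eigenvectors, the first bracket is non-negative. The same holds for
the second bracket. This imposes at most $4k$ further linear conditions on
$\dot\pi$.

\emph{The term $-\log F$.} Its second derivative is $\dot F^2/F^2-\ddot F/F$, so
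it suffices to show that $\ddot F\leq0$. By~\eqref{eq:three},
\begin{equation}
\label{eq:Fdd}
\ddot F=-\frac{h's+hs'}k+s+s'-\sum_{z,z'}\frac{\dot\gamma_{zz'}^2}{\gamma_{zz'}},
\end{equation}
where entries that vanish identically are omitted. We apply the inequality
$\dot\gamma_{zz'}^2/\gamma_{zz'}\geq2\dot\gamma_{zz'}u-\gamma_{zz'}u^2$ with
$u=f_z+f'_{z'}$ and sum. This gives
\[\sum_{z,z'}\frac{\dot\gamma_{zz'}^2}{\gamma_{zz'}}
\geq2(s+s')-\sum_z\nu_zf_z^2-\sum_{z}\nu'_{z}(f'_{z})^2-2f^T\gamma f'
\geq s+s'-2f^TMf' .\]
In the last step we used $\sum_z\nu_zf_z^2\leq s$, its primed analogue, and
$\nu^Tf=0$. Finally, evaluating the quadratic form $S$ on the vector $(h'f,hf')$
and dividing by $hh'$ yields
\[2f^TMf'\leq\frac{h's+hs'}k .\]
Substituting both estimates into~\eqref{eq:Fdd} gives $\ddot F\leq0$.
\end{proof}

For $\delta>0$, let
$\Omega_\delta=\{\pi\in\Pi\mid\pi_e>\delta\text{ for all }e\in E\}$. This is an
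open convex set whose closure lies in the interior of $\Pi$.

\begin{proposition}
\label{prop:tests}
Consider finitely many tests with parameters $k_1,\dots,k_m$. The set $A$ of
couplings in $\Omega_\delta$ that pass all of them has $H_i(A)=0$ for
$i>\sum_j(4k_j+3)$.
\end{proposition}
\begin{proof}
Let $S_j,F_j$ belong to the $j$-th test, and define on $A$
\[\Phi(\pi)=-\sum_{e\in E}\log(\pi_e-\delta)-\sum_j(\log\det S_j+\log F_j).\]
The arguments of the logarithms are continuous on $\overline A$, and at each point
of $\partial A$ one of them vanishes. So $\Phi$ tends to $+\infty$ at
$\partial A$. The terms $-\log(\pi_e-\delta)$ are convex. We intersect the
subspaces given by Lemma~\ref{lem:hessian} and apply Lemma~\ref{lem:morse}.
\end{proof}

\subparagraph*{Optimal channels}
Let $\mu$ be a positive distribution on $X$, and let $a\geq1$ be an integer.
Consider the distributions $\gamma$ on $X\times X$ that have both marginals equal
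to $\mu$ and are supported on pairs at distance at most $a-1$. They form a compact
convex set, which contains $\diag(\mu)$. On this set,
$\Inf(\gamma)=2\Ent(\mu)-\Ent(\gamma)$ is strictly convex, so it has a unique
minimizer $\gamma_a(\mu)$. We put
\[J_a(\mu)=\Inf(\gamma_a(\mu)),\qquad Q_a(\mu)=\diag(\mu)^{-1}\gamma_a(\mu).\]
The channel $Q_a(\mu)$ preserves $\mu$ and moves points by at most $a-1$. In
particular, $Q_1(\mu)$ is the identity and $J_1(\mu)=\Ent(\mu)$. The following is
checked in the appendix.

\begin{lemma}
\label{lem:continuity}
The channel $Q_a(\mu)$ depends continuously on the positive distribution $\mu$.
\end{lemma}

\section{Approximation scheme}
\label{section:scheme}

Our scheme keeps the barcode in low degrees and discards it in high degrees. The
work lies in showing that only short bars are discarded.

Fix an integer $r\geq1$. We call a distribution $\mu$ on $X$ \emph{concentrated}
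if there is a point $x\in X$ with
\[\mu(B(x,r))>\tfrac12\qquad\text{and}\qquad\sum_y\mu_y\,d(x,y)<r+2 .\]
The concentrated distributions form an open set $\mathcal C$ in the simplex of all
distributions, and $\ri_1\subseteq\mathcal C$. Let $L\geq\log2$ be any number such
that
\begin{equation}
\label{eq:L}
\Ent(\mu)\leq L\qquad\text{for all }\mu\in\mathcal C .
\end{equation}
If $X$ has $n\geq2$ points, we can take $L=\log n$. We set
\[\ell=r+1,\qquad K=(20L)^{1+1/r},\qquad\kappa=\frac1{160\ell},\qquad
p_0(L,r)=12K+9\log_2\ell .\]

\subparagraph*{Concentration}
Let $T$ be the set of all integers $a\geq2$ of the form
$\lfloor\ell/2^i\rfloor$ or $\lceil\ell/2^i\rceil$ with $i\geq0$. For $a\in T$,
write $a'=\lfloor a/2\rfloor$ and $a''=\lceil a/2\rceil$. The appendix verifies
the following elementary facts.

\begin{lemma}
\label{lem:T}
The set $T$ contains $2$ and $\ell$, and $a',a''\in T\cup\{1\}$ for all $a\in T$.
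Moreover, $|T|\leq3\log_2\ell$ and $\sum_{a\in T}1/a\leq3$.
\end{lemma}

The \emph{tests of} a positive distribution $\mu$ are the triples
\[\big(Q_{a'}(\mu),\;Q_{a''}(\mu),\;K/a\big),\qquad a\in T.\]

\begin{lemma}
\label{lem:concentration}
Let $\pi$ be an interior coupling that passes the tests of its own marginal $\mu$.
If $\Ent(\mu)\leq L$, then $\mu$ is concentrated.
\end{lemma}
\begin{proof}
Put $g_a=J_a(\mu)+3\kappa$, and consider the test with index $a\in T$.
By~\eqref{eq:h}, we have $h\leq g_{a'}$ and $h'\leq g_{a''}$. The output
distribution $\gamma$ has both marginals equal to $\mu$. It is supported on pairs
at distance at most $(a'-1)+1+(a''-1)=a-1$. Hence $J_a(\mu)\leq\Inf(\gamma)$, and
Lemma~\ref{lem:passing} gives
\[g_a\leq\frac aK\,g_{a'}g_{a''}+8\kappa .\]
Define $G_a=K(20L)^{-a/r}/(10a)$. This sequence decreases from $G_1=2L$ to
$G_\ell=1/(10\ell)=16\kappa$. We claim that $g_a\leq G_a$ for $a\in T\cup\{1\}$.
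First, $g_1\leq L+3\kappa\leq G_1$. For $a\in T$, we have $a^2\leq\frac92a'a''$, so
by induction
\[g_a\leq\frac aKG_{a'}G_{a''}+8\kappa
=\frac{a^2}{10a'a''}\,G_a+\frac12G_\ell\leq\frac9{20}G_a+\frac12G_a\leq G_a .\]
In particular, $J_\ell(\mu)\leq1/20$. By~\eqref{eq:jensen}, two independent samples
from $\mu$ are at distance at most $r$ with probability at least $e^{-1/20}>1/2$.
So some point $x$ has $\mu(B(x,r))>1/2$.

It remains to bound $m=\sum_y\mu_yd(x,y)$. Put $f_y=d(x,y)-m$ and
$v=\sum_y\mu_yf_y^2$. In the test with index $2$, both channels are the identity,
and $h/k=h'/k\leq4L/K\leq1/5$. We evaluate $S$ on $(f,f)$ and use $\mu^Tf=0$ and the
choice of $\eps$. This gives
\[f^T\pi f\leq\tfrac15f^TDf\leq\tfrac15(v+1).\]
On the other hand, $2v-2f^T\pi f=\sum_{y,z}\pi_{yz}(f_y-f_z)^2\leq1$, because $\pi$
is supported on $E$. Together these give $v\leq7/8$. If $m$ were at least $r+2$, the
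ball $B(x,r)$ alone would contribute more than $2$ to $v$. So $m<r+2$.
\end{proof}

\subparagraph*{Vanishing in high degrees}
We now combine the two topological lemmas with the concentration lemma.

\begin{proposition}
\label{prop:vanishing}
If~\eqref{eq:L} holds, then $H_p(\ri_1)\to H_p(\ri_{2r})$ is zero for all
$p>p_0(L,r)$.
\end{proposition}
\begin{proof}
We first move $\ri_1$ into the interior of $\Pi$. Fix an interior coupling
$\pi^\circ$, and define $\iota_t:\ri_1\to\Pi$ by
$\iota_t(\mu)=(1-t)\mu\mu^T+t\pi^\circ$. Both $\ri_1$ and the set of all channels
are compact. By Lemma~\ref{lem:passing}, there is thus a $\tau\in(0,1)$ with the
following property. For all $t\in[0,\tau]$ and $\mu\in\ri_1$, the coupling
$\iota_t(\mu)$ has its marginal in $\mathcal C$, and it passes $(Q,Q',K/a)$ for all
channels $Q,Q'$ and all $a\in T$. Choose $\delta>0$ such that
$\Omega=\Omega_\delta$ contains the image of $\iota_\tau$.

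For $b\in\overline\Omega$, let $A_b$ be the set of couplings in $\Omega$ that pass
the tests of $\mu_b$. By Lemma~\ref{lem:continuity}, the set
$\{(b,\pi)\mid\pi\in A_b\}$ is open. By Proposition~\ref{prop:tests} and
Lemma~\ref{lem:T}, the homology of $A_b$ vanishes above degree
\[\sum_{a\in T}\Big(\frac{4K}a+3\Big)\leq12K+9\log_2\ell=p_0(L,r).\]
The image of $\iota_\tau$ lies in every $A_b$. So Lemma~\ref{lem:gluing} shows that
$\iota_\tau$ induces zero on $H_p$, as a map into $U=\{b\in\Omega\mid b\in A_b\}$.

By Lemma~\ref{lem:concentration}, taking marginals maps $U$ into
$\mathcal C\cup\{\Ent>L\}$. By~\eqref{eq:L}, this is a disjoint union of two open
sets, so $H_p(\mathcal C)$ is a direct summand of its homology. Hence the marginal
of $\iota_\tau$, as a map $\ri_1\to\mathcal C$, induces zero on $H_p$. Letting $t$
decrease to $0$ deforms this map, within $\mathcal C$, into the inclusion
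$\ri_1\subseteq\mathcal C$.

Finally, for $\mu\in\mathcal C$, let $\psi(\mu)$ be the distribution whose weight at
$x$ is proportional to $\max\{0,\mu(B(x,r))-1/2\}$. Two balls of mass greater than
$1/2$ intersect, so $\psi$ is a continuous map $\mathcal C\to\ri_{2r}$. If
$\mu\in\ri_1$, then every point in the support of $\psi(\mu)$ is within
$r+1\leq2r$ of every point in the support of $\mu$. So the segment from $\mu$ to
$\psi(\mu)$ lies in $\ri_{2r}$. Therefore the inclusion $\ri_1\subseteq\ri_{2r}$
factors up to homotopy through $\ri_1\subseteq\mathcal C$, and it induces zero on
$H_p$.
\end{proof}

\begin{theorem}
\label{thm:vanishing}
Let $X$ be a metric space with $n\geq2$ points, let $r\geq1$ be an integer, and let
$\alpha>0$. Then $H_p(\ri_\alpha)\to H_p(\ri_{2r\alpha})$ is zero whenever
\[p>12\,(20\log n)^{1+1/r}+9\log_2(r+1).\]
\end{theorem}
\begin{proof}
Rescale so that $\alpha=1$, and apply Proposition~\ref{prop:vanishing} with
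$L=\log n$.
\end{proof}

For $r_0=\lceil\log(20\log n)\rceil$, the threshold is $O(\log n)$. Applying the
theorem with $r=\min\{\lfloor c/2\rfloor,r_0\}$ gives the upper bound
in~\eqref{eq:main}.

Condition~\eqref{eq:L} is local, so it can also be verified from the doubling
dimension. The proof of the next lemma is a packing argument, given in the appendix.

\begin{lemma}
\label{lem:doubling}
Let $X$ have doubling dimension at most $\Delta$, where $\Delta\geq1$. Let
$Y\subseteq X$ have all pairwise distances greater than $1/6$. Then $Y$
satisfies~\eqref{eq:L} with $L=2\Delta\log(24(r+3))$.
\end{lemma}

\begin{theorem}
\label{thm:doubling}
Let $X$ be a finite metric space of doubling dimension at most $\Delta$, where
$\Delta\geq1$. Let $r\geq1$ be an integer and $\alpha>0$. Then
$H_p(\ri_\alpha)\to H_p(\ri_{3r\alpha})$ is zero whenever
$p>p_0\big(2\Delta\log(24(r+3)),r\big)$. This threshold is
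$O(\Delta^{1+1/r}\log(2r))$.
\end{theorem}
\begin{proof}
Rescale so that $\alpha=2/3$, and let $Y$ be a maximal set as in
Lemma~\ref{lem:doubling}. Sending each point to a nearest point of $Y$ moves it by
at most $1/6$. This defines a simplicial map $\ri_{2/3}(X)\to\ri_1(Y)$. A simplex
and its image together span a simplex of $\ri_1(X)$. So the inclusion
$\ri_{2/3}(X)\subseteq\ri_{2r}(X)$ factors up to homotopy through
$\ri_1(Y)\subseteq\ri_{2r}(Y)$, and Proposition~\ref{prop:vanishing} applies to $Y$.
\end{proof}

\subparagraph*{Dimension reduction}
Passing to a skeleton would create spurious bars in its top degree. This is avoided
by keeping only those top simplices that destroy a class.

\begin{lemma}
\label{lem:truncation}
Fix a field and an integer $k\geq0$. Every nested filtration of a finite complex has
a subfiltration of dimension at most $k+1$ that has the same persistent homology in
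degrees up to $k$, and no homology in higher degrees.
\end{lemma}
\begin{proof}
Keep the $k$-skeleton. Go through the $(k+1)$-simplices in order of appearance, and
keep a simplex if its boundary is not spanned by the boundaries of those kept before.
At every scale, the boundaries of the kept simplices form a basis of the
$k$-boundaries of the original complex.
\end{proof}

\begin{theorem}
\label{thm:approx}
Fix a field, and let $X$ be a metric space with $n$ points.
\begin{enumerate}
\item For every integer $r\geq1$, the Rips filtration contains a
$\sqrt{2r}$-approximation of dimension $k=O((\log n)^{1+1/r})$. It has $n^{O(k)}$
simplices in total and can be computed with $n^{O(k)}$ operations.
\item In particular, it contains an $O(\sqrt{\log\log n})$-approximation of dimension
$O(\log n)$ and size $n^{O(\log n)}$.
\item If $X$ has doubling dimension at most $\Delta$, where $\Delta\geq1$, then for
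every fixed $r\geq1$ there is a nested $\sqrt{3r}$-approximation of dimension
$O(\Delta^{1+1/r})$ with $n2^{O(\Delta^{2+1/r})}$ simplices in total.
\end{enumerate}
\end{theorem}
\begin{proof}
For the first part we may assume $r\leq r_0$. Apply Lemma~\ref{lem:truncation} to the
Rips filtration, in degree $\lfloor p_0(\log n,r)\rfloor$. Up to this degree the
result is exact. In higher degrees it is the zero module, which is a
$\sqrt{2r}$-approximation by Theorem~\ref{thm:vanishing}. The construction is one
Gaussian elimination on a boundary matrix. The second part is the case $r=r_0$.

For the third part, Sheehy~\cite{sheehy} provides a nested $(3/2)$-approximation
whose $k$-skeleton has $n2^{O(\Delta k)}$ simplices, for every $k\geq1$. Apply
Lemma~\ref{lem:truncation} to it at the threshold of Theorem~\ref{thm:doubling}, and
note that $3/2<\sqrt{3r}$.
\end{proof}

None of these bounds depends on the spread of the point set.

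\subparagraph*{A systolic inequality}
Gromov's extension argument~\cite{gromov} converts Theorem~\ref{thm:vanishing} into a
lower bound on vertex numbers.

\begin{corollary}
\label{cor:systole}
Let $Y$ be a connected simplicial complex with $n$ vertices, and let
$f:Y\to K(G,1)$ be a map that is non-zero on $H_p$, where $p\geq1$. Let $r\geq1$ be an
integer, and suppose that $f$ sends every closed edge path of length at most $6r$ to a
contractible loop. Then
\[\log n=\Omega\big(p^{\,r/(r+1)}\big),\]
with an absolute constant. In particular, $n=2^{\Omega(p)}$ if $r\geq\log p$.
\end{corollary}
\begin{proof}
Give the vertices of $Y$ the edge path metric, so that
$Y\subseteq\ri_1\subseteq\ri_{2r}$. Extend $f$ to each new edge of $\ri_{2r}$ by
following a shortest path. By assumption, $f$ then extends over the new triangles, and
by asphericity over all of $\ri_{2r}$. So $H_p(\ri_1)\to H_p(\ri_{2r})$ is non-zero,
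and $p\leq p_0(\log n,r)$.

We may assume that $p$ is large. We may also assume that $r\leq\lceil\log p\rceil$,
since lowering $r$ to this value changes $p^{r/(r+1)}$ by a factor of at most $e$.
Then $9\log_2(r+1)\leq p/2$, and hence $(20\log n)^{1+1/r}\geq p/24$.
\end{proof}

The corollary applies, for example, to every triangulation of $\RP^p$ or of a closed
aspherical $p$-manifold whose edge systole exceeds $6r$.

\section{A lower bound for approximation schemes}
\label{section:lower}

We cover a high-dimensional sphere symmetrically by few sets, in such a way that every
chain of overlapping sets from a set to its antipode is long. The antipodal quotient
then carries a long bar. The idea, which appears with two levels in~\cite{aak}, is to
describe a point by its magnitude in every block of coordinates, and by its actual
position in only a few blocks.

\subparagraph*{Setup}
Fix integers $\ell\geq1$ and $b\geq m\geq1$ with $p:=bm^\ell-1\geq1$, and put
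$q=8\ell^2$. Take the rooted tree of depth $\ell$ in which each inner node has $m$
ordered children. Write a vector $\xi\in\R^{p+1}$ as a family of blocks
$\xi_i\in\R^b$, indexed by the leaves $i$. All norms are maximum norms, and
$\Sph^p=\{\xi\mid\|\xi\|=1\}$.

A \emph{profile} $y$ assigns a value $y_i\in\{0,1/q,\dots,1\}$ to each leaf. For a node
$v$, let $y(v)$ be the largest value on a leaf in the subtree of $v$. The
\emph{favorite child} of an inner node $v$ is its first child $v'$ with $y(v')=y(v)$.
A leaf is \emph{visible} for $y$ if its path from the root steps to a favorite child at
least once. At each depth, exactly a fraction $1/m$ of the paths do so. Hence at most
$\ell m^{\ell-1}$ leaves are visible.

A \emph{label} $\lambda=(y,x)$ consists of a profile $y$ and, for each visible leaf $i$,
a vector $x_i\in[-1,1]^b$ whose coordinates are multiples of $1/q$. It defines the open
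set
\[U_\lambda=\Big\{\xi\in\Sph^p\;\Big|\;
\big|\|\xi_i\|-y_i\big|<\tfrac1q\text{ for all }i,\quad
\|\xi_i-x_i\|<\tfrac1q\text{ for all visible }i\Big\}.\]
Let $\tilde X$ be the set of labels with $U_\lambda\neq\emptyset$. By rounding, these
sets cover $\Sph^p$. The label $-\lambda=(y,-x)$ satisfies $U_{-\lambda}=-U_\lambda$.
A label consists of at most $m^\ell+\ell bm^{\ell-1}$ numbers, each with at most
$2q+1\leq17\ell^2$ possible values. Therefore
\begin{equation}
\label{eq:count}
\log|\tilde X|\leq(\ell+1)\,bm^{\ell-1}\log(17\ell^2).
\end{equation}
Join two labels by an edge if their sets intersect. The graph is connected because the
sphere is, and we give $\tilde X$ its path metric.

\subparagraph*{Distance between antipodes}
Any $\ell$ consecutive labels on a path see a common block of large norm. This prevents
a quick change of sign.

\begin{lemma}
\label{lem:antipodes}
Every $\lambda\in\tilde X$ satisfies $d(\lambda,-\lambda)>\ell$.
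\end{lemma}
\begin{proof}
Otherwise there are labels $\lambda^j=(y^j,x^j)$ for $0\leq j\leq\ell$, with repetitions
allowed, such that $\lambda^\ell=-\lambda^0$ and consecutive sets intersect. Consecutive
profiles differ by less than $2/q$ on each leaf. So $|y^j(v)-y^0(v)|\leq2\ell/q$ for all
$j$ and all nodes $v$.

Descend from the root, and at depth $j=0,\dots,\ell-1$ step to the favorite child for
$y^j$. We reach a leaf $i$ that is visible for $y^0,\dots,y^{\ell-1}$, and also for
$y^\ell=y^0$. At the root, the value of $y^0$ is at least $1-1/q$. The step at depth $j$
preserves the value of $y^j$, so it lowers the value of $y^0$ by at most $4\ell/q$. Since
$U_{\lambda^0}$ is non-empty, we obtain
\[\|x^0_i\|\geq y^0_i-\frac2q\geq1-\frac{4\ell^2+3}q .\]
On the other hand, consecutive vectors $x^j_i$ differ by less than $2/q$, so
$2\|x^0_i\|=\|x^0_i-x^\ell_i\|<2\ell/q$. It follows that
$q<4\ell^2+\ell+3\leq8\ell^2$, a contradiction.
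\end{proof}

\subparagraph*{Persistence of the projective class}
Let $X$ be the set of pairs $[\lambda]=\{\lambda,-\lambda\}$, with the quotient metric
$d([\lambda],[\lambda'])=\min\{d(\lambda,\lambda'),d(\lambda,-\lambda')\}$.

\begin{lemma}
\label{lem:projective}
If $1\leq c\leq\ell/3$, then $H_p(\ri_1(X);\F_2)\to H_p(\ri_c(X);\F_2)$ is non-zero.
\end{lemma}
\begin{proof}
We claim that $\ri_c(\tilde X)\to\ri_c(X)$ is a double cover. Take a simplex of
$\ri_c(X)$ and a lift $\lambda$ of one of its vertices. By Lemma~\ref{lem:antipodes},
every other vertex has exactly one lift within distance $c$ of $\lambda$. Two such lifts
$\lambda',\lambda''$ are within $2c$ of each other. If $d(\lambda',-\lambda'')\leq c$, then
$d(\lambda'',-\lambda'')\leq3c\leq\ell$, which is impossible. So
$d(\lambda',\lambda'')\leq c$. Thus every simplex has exactly two lifts, and they are
disjoint. This proves the claim. Let $w\in H^1(\ri_c(X);\F_2)$ be the class of the cover.

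Map $\xi\in\Sph^p$ to the distribution on $\tilde X$ whose weight at $\lambda$ is
proportional to the distance from $\xi$ to $\Sph^p\setminus U_\lambda$. This is a
continuous map $\Sph^p\to\ri_1(\tilde X)$ that commutes with negation. It descends to a
map $\RP^p\to\ri_1(X)\subseteq\ri_c(X)$, along which the double cover pulls back to
$\Sph^p\to\RP^p$. So $w$ pulls back to the generator of $H^1(\RP^p;\F_2)$, and $w^p$ is
non-zero on the image of the fundamental class of $\RP^p$.
\end{proof}

\begin{theorem}
\label{thm:lower}
Let $c\geq1$ be an integer, let $\ell=3c$, and suppose that
\[\Lambda:=\frac{\log n}{(\ell+1)\log(17\ell^2)}\geq2 .\]
Then there is a metric space with at most $n$ points for which
$H_p(\ri_1;\F_2)\to H_p(\ri_c;\F_2)$ is non-zero in some degree
$p\geq\frac14\Lambda^{1+1/(3c)}-1$. Every $\sqrt c$-approximation of its Rips filtration
over $\F_2$ has dimension at least $p$.
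\end{theorem}
\begin{proof}
Take $m=\lfloor\Lambda^{1/\ell}\rfloor$ and $b=\lfloor\Lambda/m^{\ell-1}\rfloor$. Then
$b\geq m$, $bm^\ell\geq2$, and $\Lambda/2\leq bm^{\ell-1}\leq\Lambda$.
By~\eqref{eq:count}, $|X|\leq n$. Moreover,
$p+1=bm^\ell\geq\Lambda m/2\geq\Lambda^{1+1/\ell}/4$. The first claim now follows from
Lemma~\ref{lem:projective}. For a $\sqrt c$-approximation $(\mathcal K_\alpha)$, the
non-zero map factors through $H_p(\mathcal K_{\sqrt c})$, so this complex has a
$p$-simplex.
\end{proof}

Since $((\ell+1)\log(17\ell^2))^{1/\ell}$ is bounded, this gives the lower bound
in~\eqref{eq:main}; that bound is trivial if $\Lambda<2$. If
$c\leq\log\log n/(7\log\log\log n)$, then $p/\log n$ tends to infinity. So approximations
of dimension $O(\log n)$ need a factor $\Omega(\sqrt{\log\log n/\log\log\log n})$, which
nearly matches Theorem~\ref{thm:approx}.

The construction also limits Corollary~\ref{cor:systole}. Take $\ell=6r$ and $b=m$, and let
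$f$ classify the double cover of $Y=\ri_1(X)$. By Lemma~\ref{lem:antipodes} and the proof of
Lemma~\ref{lem:projective}, the hypotheses of the corollary hold. For fixed $r$,
inequality~\eqref{eq:count} gives $\log n=O(p^{1-1/(6r+1)})$. Hence the optimal exponent in
the corollary is $1-\Theta(1/r)$.

\section{Conclusion}
\label{section:conclusion}

Preserving the geometry of an $n$-point metric space up to a constant factor $c$ can take
$n^{\Omega(1/c)}$ dimensions. We have shown that the homology that survives a factor $c$ is
confined to $(\log n)^{1+\Theta(1/c)}$ dimensions. Equivalently, the least number of points
that can carry such a class in degree $p$ is $\exp(p^{1-\Theta(1/c)})$.

The main remaining question is whether a quality polynomial in $\log\log n$ can be reached
with polynomial size. A single bar in degree $O(\log n)$ can be represented with polynomially
many simplices. After Theorem~\ref{thm:vanishing}, what is missing is therefore a bound on the
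\emph{number} of long bars in these degrees. Our proof bounds the indices of critical points,
but it does not count them.

The constant in the exponent lies between $1/(3c)$ and about $2/c$, and we do not know its
value. Our lower bound is proved only over $\F_2$. Finally, Lemma~\ref{lem:gluing} is a
statement about homology. It would be interesting to know whether
$\ri_\alpha\subseteq\ri_{2r\alpha}$ factors, up to homotopy, through a complex of dimension
$O((\log n)^{1+1/r})$.

\appendix

\section{Missing proofs}

\subparagraph*{Proof of Lemma~\ref{lem:continuity}}
It suffices to show that $\gamma_a(\mu)$ is continuous. Let $\mu^j\to\mu$ be positive
distributions, and let $\gamma$ be a limit point of the sequence $\gamma_a(\mu^j)$. Then
$\gamma$ is admissible for $\mu$. The numbers $t_j=\min_x\mu^j_x/\mu_x$ tend to $1$. The
distributions
\[t_j\,\gamma_a(\mu)+\diag(\mu^j-t_j\mu)\]
are admissible for $\mu^j$ and tend to $\gamma_a(\mu)$. By minimality and the continuity of
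$\Inf$, we get $\Inf(\gamma)\leq\Inf(\gamma_a(\mu))$. Uniqueness of the minimizer gives
$\gamma=\gamma_a(\mu)$. Since the sequence lies in a compact set, it converges to
$\gamma_a(\mu)$.

\subparagraph*{Proof of Lemma~\ref{lem:T}}
Clearly $\ell\in T$. If $a$ is a rounding of a real number $t$, then $a'$ and $a''$ lie between
$\lfloor\lfloor t\rfloor/2\rfloor=\lfloor t/2\rfloor$ and
$\lceil\lceil t\rceil/2\rceil=\lceil t/2\rceil$. So they are roundings of $t/2$, and they are
positive if $a\geq2$. Thus $a',a''\in T\cup\{1\}$. For the smallest $a\in T$, this forces
$a''=1$, so $a=2$.

An interval $[2^j,2^{j+1})$ contains at most one of the numbers $\ell/2^i$. Any element of $T$
in this interval is either $2^j$ or a rounding of that number, so there are at most three of
them. Summing over $1\leq j\leq\log_2\ell$ gives $|T|\leq3\log_2\ell$ and
$\sum_{a\in T}1/a\leq3\sum_{j\geq1}2^{-j}=3$.

\subparagraph*{Proof of Lemma~\ref{lem:doubling}}
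Let $t\geq1$. Applying the doubling property $\lceil\log_2(12t)\rceil$ times covers a ball of
radius $t$ by at most $(24t)^\Delta$ balls of radius at most $1/12$. Each of them contains at
most one point of $Y$. So $|B(x,t)\cap Y|\leq(24t)^\Delta$ for every $x$.

Let $\mu$ be a concentrated distribution on $Y$, with witness $x$. Draw $y$ from $\mu$, and put
$t=\lfloor d(x,y)\rfloor+1$. This is a positive random integer with mean $m<r+3$. Its entropy
is at most that of the geometric distribution with mean $m$, which is at most $1+\log m$. Given
$t$, the point $y$ takes at most $(24t)^\Delta$ values. By the chain rule for entropy and the
concavity of the logarithm,
\[\Ent(\mu)\leq1+\log(r+3)+\Delta\log(24(r+3))\leq2\Delta\log(24(r+3)).\]

\end{document}
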